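# Deterministic Decremental Shortest Paths with Single-Exponential Stretch

Claude

*Autonomous unpublished manuscript*

## Abstract

We give two deterministic algorithms for approximate shortest paths in an undirected graph with $n$ vertices, $m$ edges and lengths in $[1,L]$ that undergoes edge deletions. Both report paths as well as distances.

For single-source shortest paths we obtain a $(1+\epsilon)$-approximation in total update time $m\cdot 2^{O(\log^{2/3}n)}\log(2L)$, for constant $\epsilon$. Chuzhoy and Saranurak achieved $n^{2+o(1)}\log L$. The best later deterministic bound with path reporting has overhead $2^{O(\log^{83/84}n\log\log n)}$ per edge.

For all-pairs shortest paths we obtain stretch $2^{O(k)}$ in total update time $O(mn^{1/k}\log(2L))$. The best previous deterministic stretch at this running time was $2^{\mathrm{poly}(k)}$.

Both results come from a new data structure, the *beacon*, which keeps a large set of vertices close to a common root under adversarial deletions. It is recursive, it loses only a constant factor in length per level, and it uses no expanders.

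## 1 Introduction

Let $G$ be an undirected graph with $n$ vertices, $m$ edges and edge lengths in $[1,L]$, whose edges are deleted one at a time. In decremental single-source shortest paths (SSSP), a query asks for an approximate distance, or an approximate shortest path, from a fixed source $s$ to a given vertex. In decremental all-pairs shortest paths (APSP), the query specifies both endpoints. The approximation factor is called the *stretch*. The *total update time* covers the initialization and all deletions.

We study deterministic algorithms. They remain correct when deletions depend on earlier answers, as happens when the data structure is used inside a flow or cut algorithm.

**SSSP.** Chuzhoy and Saranurak [CS21] gave a deterministic $(1+\epsilon)$-approximation with total update time $n^{2+o(1)}\epsilon^{-2}\log L$ that reports a path $P$ in time almost linear in $|P|$. Bernstein, Probst Gutenberg and Saranurak [BGS21] reduced the update time to $m^{1+o(1)}\log L$. Kyng, Meierhans and Probst Gutenberg [KMP24] lowered the subpolynomial factor to $2^{O(\log^{83/84}n\log\log n)}$. Recently, Cui, Li, Miao and Wang [CLMW26] achieved time $m^{1+o(1)}\epsilon^{-1}\log L$ even in directed graphs. Their decremental algorithm reports only distances, and it relies on a cut data structure of quality $2^{O(\log^{5/6}n\log\log n)}$. We prove the following.

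**Theorem 1.1 (SSSP).** *There is a deterministic algorithm that, given $G$, a source $s$ and $\epsilon\in(1/n,1)$, has total update time*
$$m\cdot 2^{O\left(\log^{2/3}n+\sqrt{\log n\,\log(1/\epsilon)}\right)}\cdot\log(2L)$$
*and supports two queries:*

- *dist-query$(s,v)$: return a value between $\mathrm{dist}(s,v)$ and $(1+\epsilon)\,\mathrm{dist}(s,v)$, in time $O(\log\log(nL))$;*
- *path-query$(s,v)$: if $s$ and $v$ are connected, return a simple $s$-$v$ path $P$ of length at most $(1+\epsilon)\,\mathrm{dist}(s,v)$, in time $O(|P|\,\epsilon^{-1}\log^3 n+\log\log(nL))$.*

The gain is for $\epsilon$ that is not too small, for example $\epsilon\ge 2^{-\log^{1/3}n}$. The dependence on polynomially small $\epsilon$ is better in [CS21, CLMW26].

**APSP.** The second theorem of [CS21] treats unweighted graphs. It has stretch $3\cdot2^k$, additive error $n^{o(1)}$, and total update time $n^{2.5+2/k+o(1)}$. Later deterministic algorithms spend $n^{O(1/k)}$ time per update. Their stretch is $(\log n)^{2^{O(k)}}$ in [Chu21], $(\log\log n)^{2^{\mathrm{poly}(k)}}$ in [CZ23], and $2^{\mathrm{poly}(k)}$ in the work of Haeupler, Long and Saranurak [HLS24]. The last two also allow insertions, and [HLS24] has worst-case update time. For deletions, we make the exponent linear in $k$.

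**Theorem 1.2 (APSP).** *There is a constant $c>0$ and a deterministic algorithm that, given $G$ and an integer $1\le k\le c\log^{1/3}n$, has total update time $O(mn^{1/k}\log(2L))$ and supports two queries:*

- *dist-query$(u,v)$: return a value between $\mathrm{dist}(u,v)$ and $2^{O(k)}\mathrm{dist}(u,v)$, in time $O(\log\log(nL))$;*
- *path-query$(u,v)$: if $u$ and $v$ are connected, return a simple $u$-$v$ path of length at most $2^{O(k)}\mathrm{dist}(u,v)$, in time $2^{O(k)}|P^*|\log^2n+O(\log\log(nL))$. Here $P^*$ is a shortest $u$-$v$ path with the fewest edges.*

For example, stretch $\log n$ now costs $n^{O(1/\log\log n)}$ amortized time per deletion. We have not optimized the constants, which are large.

One would most like to match deterministically the stretch $(2+\epsilon)k-1$ that Chechik [Che18] obtains against an oblivious adversary. We do not achieve this, nor polylogarithmic overhead in Theorem 1.1. Appendix A describes an obstacle to subexponential stretch with path reporting.

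**Technical Highlights.** The central task is to certify that a large vertex set has small diameter, while the adversary keeps destroying the certificate. The short-path oracle of [CS21] embeds a smaller expander into a given expander and recurses. Chuzhoy [Chu23] replaces the expanders by graphs built from matchings between distant sets. In such a recursion, one edge of the smaller graph may stand for a path as long as the diameter of the larger graph. These diameters multiply over the levels.

We also embed a smaller graph and recurse, but our smaller graph has edges of many lengths. An edge of length $4^i$ is added only when a hierarchical clustering gets stuck at its $i$-th level, and it stands for a path only a constant factor longer. Geometrically growing radii of this kind are familiar from near-additive spanners [EP04, TZ06]. The new point is that the clustering gets stuck at most $(8k)^k$ times, even under adversarial deletions. This number enters the running time but not the stretch.

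To pass from this tool to shortest paths, we follow the framework of robust cores, coverings and approximate balls of [BGS21]. We use congestion balancing [BGS20], monotone Even–Shiloach trees [HKN16], and a scale-by-scale construction as in [LN22]. We prove the versions that we need.

**Organization.** Section 2 contains preliminaries. Section 3 constructs beacons. Section 4 uses them to handle bounded-degree graphs. Sections 5 and 6 deduce the two theorems.

## 2 Preliminaries

The input graph is simple and initially has no isolated vertices, and $n$ exceeds a suitable constant. Logarithms are base 2, and powers of two may have negative exponents.

We write $\ell(P)$ for the length of a walk $P$ and $|P|$ for its number of edges. The ball $B(v,r)$ consists of the vertices within distance $r$ of $v$. For a graph $\Gamma$, $|\Gamma|$ is the number of its vertices and edges. Distances refer to the current graph. A deleted vertex is at infinite distance from every vertex, including itself. Pairs are ordered and may have equal entries.

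**Even–Shiloach Trees.** Suppose a graph $\Gamma$ with positive integer lengths undergoes edge and vertex deletions, and a source set only loses vertices. An ES-tree [ES81] maintains distances and shortest paths from the sources, up to distance $\rho$, in total time $O(|\Gamma|\rho)$.

**Dictionaries.** A dictionary on $a$ fixed keys with constant lookup time can be built deterministically in time $O(a\log a)$ [HMP01].

**Normal Graphs.** A graph is *normal* if it has maximum degree 3 and its lengths are positive integers bounded by a fixed polynomial in its number of vertices.

Let $h$ be the least power of two that is at least $2\lceil\log n\rceil$. For a power of two $z$, define a normal graph $G_z$ with $O(m)$ vertices as follows. Replace each vertex of $G$ by a balanced binary tree with unit lengths and one leaf per incident edge, and identify the vertex with the root. For each edge $e$ with $\ell(e)\le zn^5$, join its two leaves by an edge of length $h\lceil \ell(e)/z\rceil$. The following is immediate.

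**Observation 2.1.** *A path $P$ of $G$ with $\ell(P)\le zn^5$ yields a walk in $G_z$ of length at most $(h/z)(\ell(P)+2z|P|)$. A walk of length $a$ between two roots of $G_z$ can be converted, in time $O(a)$, into a simple path of $G$ of length at most $az/h$.*

**Parameters.** From here to the end of Section 4, $G=(V,E)$ is a normal graph with $n$ vertices. Fix an integer $k\ge1$ and $\epsilon\in(0,1)$, and define:

- $\alpha=5(8^k+1)$;
- a power of two $\eta=\Theta(\epsilon/\log n)$, with a small enough constant;
- $\theta$, the least power of two that is at least $64\alpha/\eta$, and $\lambda=\theta^k$;
- $b=\lceil n^{1/k}\rceil\lambda^{C}$, for a large enough constant $C$.

Then $b=n^{1/k}(2^k\epsilon^{-1}\log n)^{O(k)}$, $b^k\ge n$, and
$$b>\max\{(8k)^k,\ 4^{k+56},\ 100\cdot4^k\lambda^2/\eta,\ 100\log n\}.$$
We aim for total time $nb^{O(1)}$. We may assume $b\le n$, since otherwise we can afford to recompute all shortest paths after each deletion.

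**Stars.** Suppose some vertices of a graph $\Gamma$ have colors from $\{1,\dots,n\}$. An *$(a,\rho)$-star* consists of a *center*, $a$ *leaves* with distinct colors, and a simple path of length at most $\rho$ from the center to each leaf. The paths may overlap. When lengths are positive integers, a star contains at most $a(\rho+1)$ vertices.

**Lemma 2.2.** *Let $a,\rho\le b^{O(1)}$. Suppose $\Gamma$ has positive integer lengths, and its vertices may be deleted or uncolored. There is a data structure that, on request, returns an $(a,\rho)$-star or reports that none exists. It takes total time $|\Gamma|b^{O(1)}$, plus $b^{O(1)}$ per request.*

*Proof.* We use the prime hashing idea of [FKS84]. The product of the differences of $a$ distinct colors has at most $a^2\log n$ prime divisors. So these colors are distinct modulo one of the first $\lceil a^2\log n\rceil+1$ primes.

For each such prime and each residue, keep an ES-tree of depth $\rho$ from the vertices whose color has that residue. There are $b^{O(1)}$ trees. For each vertex and prime, count the trees of that prime that reach the vertex. A star exists exactly when some count is at least $a$, and the trees supply its paths. ∎

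## 3 Beacons

This section proves our main technical result. The algorithm keeps many terminals close to a root. It may give up after many deletions, or after finding a set of terminals that is sparse at some distance scale.

**Theorem 3.1 (Beacon).** *There is a deterministic algorithm whose input consists of:*

- *a graph $\Gamma$ with positive integer lengths, undergoing batches of vertex deletions;*
- *vertex capacities $\kappa(x)\in\{1,2,\dots\}\cup\{\infty\}$;*
- *a set $K$ of $N=b^p\le n$ terminals, where $p\ge0$ is an integer;*
- *an integer $w\ge1$ with $4^kw<b$.*

*The algorithm stops, **exhausted**, as soon as the total capacity of the deleted vertices reaches $N/b^{40}$. It may stop earlier, even during initialization, with a **thin outcome** $(F,Z,i)$. Here $F\subseteq V(\Gamma)$, $Z\subseteq K$, and $i\ge0$ is an integer, such that:*

- **(T1)** *$|Z|\ge N/b^{12}$ and $\kappa(F)\le |Z|^2/(Nb^9)$;*
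- **(T2)** *every ball of radius $4^iw$ in $\Gamma\setminus F$ contains at most $\min\{b^{i+38},|Z|/2\}$ vertices of $Z$.*

*Until it stops, it maintains a root vertex and a set $U\subseteq K$, the **beacon**, such that:*

- **(B1)** *$|U|\ge N/b^{15}$. The set $U$ is reset at most $b^{39}$ times, and otherwise only loses vertices.*
- **(B2)** *Every $u\in U$ has a walk of length at most $8^pw$ to the root. This walk is a concatenation of $O(8^p)$ simple paths. It can be listed in time $O(8^p)$ plus $O(1)$ per edge.*

*The total running time is $|\Gamma|b^{O(1)}$.*

The proof is by induction on $p$. Note that $p\le k$.

### 3.1 Small Instances and Cells

Suppose $p\le38$. Give each terminal its own color and look for a $(\lceil N/2\rceil,w)$-star. If there is one, its leaves form $U$ and its center is the root. The first deletion then exhausts the algorithm. If there is none, $(\emptyset,K,0)$ is a thin outcome.

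From now on $p\ge39$. Set
$$M=N/b^{35},\qquad t=p-38,\qquad\text{so that}\quad b^t=M/b^3 .$$

We first try to construct $M$ *cells*. A cell is a $(b^{24},w)$-star whose leaves are terminals, which we call the *terminals of the cell*. Give each terminal its own color, and extract stars one at a time using Lemma 2.2. After each extraction, uncolor the leaves, and remove from a working copy of $\Gamma$ every vertex $x$ that now lies in $\kappa(x)$ cells.

Suppose we get stuck. Let $F$ be the removed vertices and $Z$ the terminals that are not leaves. Then $\kappa(F)\le Mb^{24}(w+1)\le N/b^{10}$ and $|Z|\ge N/2$. Every ball of radius $w$ in $\Gamma\setminus F$ contains fewer than $b^{24}\le N/4$ vertices of $Z$. So we stop with the thin outcome $(F,Z,0)$.

### 3.2 The Smaller Graph and Its Clustering

We maintain a graph $H$ whose vertices are cells and *connectors*. Initially it consists of the $M$ cells, with no edges.

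A connector of *type* $i\in\{1,\dots,t\}$ is a $(b^3,4^iw)$-star in $\Gamma$ whose leaves are terminals of $b^3$ distinct cells. These cells are its *members*. In $H$, the connector is joined to each member by an edge of length $4^i$. Let $H_{\le i}$ be the subgraph formed by the cells and the connectors of type at most $i$. We keep two invariants:

- **(I1)** Each vertex $x$ of $\Gamma$ lies in at most $\kappa(x)$ of the connectors ever created.
- **(I2)** Connectors of the same type that are present in $H$ have disjoint member sets. In particular, there are at most $M/b^3$ of each type.

When a vertex of $\Gamma$ is deleted, we delete from $H$ all cells and connectors that contain it. We call these deletions *external*. The batch that exhausts the algorithm is not processed, so there are fewer than $2N/b^{40}=2M/b^5$ external deletions.

A *clustering* of $H$ is computed from scratch as follows. The level-0 clusters are the single cells of $H$. For $i=1,\dots,t$, repeat the following step as long as possible:

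> Find a vertex of $H_{\le i}$ that is within distance $4^i$, in $H_{\le i}$, of $b$ unmerged level-$(i-1)$ clusters. Merge these into a level-$i$ cluster.

Let $Y_i$ be the set of cells in the level-$(i-1)$ clusters that remain unmerged. Every cell of $H$ lies in some $Y_i$ or in a level-$t$ cluster. By Lemma 2.2, a clustering takes time $Mb^{O(1)}$.

**Observation 3.2.** *A level-$i$ cluster has $b^i$ cells, at pairwise distance at most $4^{i+1}$ in $H_{\le i}$.*

Indeed, by induction the distance is at most $4^i+2\cdot4^i+4^i$.

### 3.3 Repairing the Smaller Graph

Suppose a clustering has $|Y_i|\ge M/(2k)$. A *round of type $i$* consists of three steps.

1. *Discard* from $H$ all connectors of type greater than $i$. Discards are not counted as deletions.
2. Take each cell of $Y_i$ that is not a member of a type-$i$ connector of $H$. Color its terminals by the cell's level-$(i-1)$ cluster. All other vertices are uncolored.
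3. Extract $\lceil M/(6kb^3)\rceil$ stars with parameters $(b^3,4^iw)$, one at a time, and add them to $H$ as type-$i$ connectors. The search avoids every *saturated* vertex, meaning a vertex $x$ that lies in $\kappa(x)$ of the connectors created so far. After each extraction, uncolor all terminals of the new connector's members.

This preserves (I1) and (I2). If Step 3 gets stuck, we stop and output $(F,Z,i)$. Here $F$ is the set of saturated vertices and $Z$ is the set of terminals that are still colored. Section 3.6 verifies that this is a thin outcome.

The next lemma says that a connector keeps working in all later clusterings.

**Lemma 3.3.** *In any clustering, a type-$i$ connector of $H$ has fewer than $b^2$ members in $Y_i$.*

*Proof.* The connector is within distance $4^i$ of its surviving members. Since merging has ended, these members meet fewer than $b$ unmerged level-$(i-1)$ clusters. It therefore suffices to show that each level-$(i-1)$ cluster contains fewer than $b$ members.

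Suppose one contains $b$ members. By Observation 3.2, they are within distance $4^i$ of a common cell in $H_{\le i-1}$. No round of type less than $i$ has occurred since the connector was created, because it would have been discarded. Hence $H_{\le i-1}$ has only lost vertices since then.

The same distance bound therefore held in the clustering that led to the connector's creation. In that clustering, the $b$ members lay in $b$ distinct unmerged level-$(i-1)$ clusters. These could have been merged, a contradiction. ∎

### 3.4 The Main Loop

After constructing the cells, the algorithm repeats two steps.

**Step A.** Compute a clustering. If $|Y_i|\ge M/(2k)$ for some $i$, perform a round of that type and repeat Step A.

**Step B.** Choose a level-$t$ cluster $A$; Lemma 3.5 shows that one exists. Call the algorithm recursively on $H$, with unit capacities, terminal set $A$, and parameter $w'=4^{55}$. Forward external deletions to this call, and let $U'\subseteq A$ be its beacon.

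Maintain a set $A'$, initially equal to $A$. After the call has processed a batch, remove from $A'$ every cell at distance more than $4^{t+1}$ from $U'$ in $H$. This includes deleted cells. We detect such cells with an ES-tree, rebuilt whenever $U'$ is reset. Our beacon $U$ is the set of terminals of the cells in $A'$. Our root is the center of the star that is the root of the recursive call.

Step B ends, and we return to Step A, in three cases:

- The call is exhausted.
- The call has a thin outcome $(F',Z',i)$. We then delete $F'$ from $H$.
- We find that $|A'|<|A|/2$. We then *abort* the call.

### 3.5 Bounding the Number of Calls and Rounds

The rounds divide the execution into *epochs*. During an epoch, $H$ only loses vertices.

**Lemma 3.4.** *In one epoch, at most $2b^{21}$ calls are aborted and at most $4b^{30}$ calls have thin outcomes. The sets $F'$ of these outcomes have total size at most $4M/b^6$.*

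*Proof.* Call a pair of cells *near* if its distance in $H$ is at most $4^{t+1}$. At the start of a call, all pairs in $A$ are near. A pair that stops being near does not become near again in the epoch. There are $M^2$ pairs in all.

In an aborted call, more than $b^t/2$ cells leave $A'$. When such a cell leaves, it is not near any of the at least $b^{t-15}$ cells of $U'$. So at least $b^{2t-15}/2=M^2/(2b^{21})$ pairs stop being near during the call. This proves the first bound.

Now consider a thin outcome $(F',Z',i)$, just after $F'$ is deleted. By (T1), $|Z'|\ge M/b^{15}$. The radius in (T2) is $4^{i+55}$.

*Case 1: $i+55>t$.* By (T2), at least $|Z'|^2/2$ pairs stopped being near during the call. So the outcomes of this kind satisfy $\sum|Z'|^2\le2M^2$.

*Case 2: $i+55\le t$.* Apply (T2) to the ball around each cell. There are at most $Mb^{i+38}$ pairs $(z,y)$ such that $z\in Z'$ and $y$ is a cell within distance $4^{i+55}$ of $z$. Hence at least half of the cells $z\in Z'$ have at most
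$$2Mb^{i+38}/|Z'|\le 2b^{i+53}<b^{i+54}$$
cells within that distance. By Observation 3.2, such a cell cannot lie in a level-$(i+54)$ cluster for the rest of the epoch. It therefore lies in no later level-$t$ cluster of the epoch, and in no later set $Z'$. So the outcomes of this kind satisfy $\sum|Z'|\le2M$, and hence $\sum|Z'|^2\le2M^2$.

Altogether $\sum|Z'|^2\le4M^2$. Since $|Z'|\ge M/b^{15}$, there are at most $4b^{30}$ thin outcomes. By (T1), $\sum|F'|\le4M^2/b^{t+9}=4M/b^6$. ∎

**Lemma 3.5.** *At most $(8k)^k<b$ rounds are started. Whenever Step B is reached, a level-$t$ cluster exists.*

*Proof.* Consider the execution up to the end of its $b$-th epoch, or the whole execution if it is shorter. By Lemma 3.4, the number of vertices deleted from $H$ is at most
$$2M/b^5+b\cdot4M/b^6=6M/b^5.$$
So at Step B, at least $M-6M/b^5-tM/(2k)>0$ cells lie in level-$t$ clusters.

Consider a time interval with no round of type less than $i$. No type-$i$ connector is discarded in it. At most $6M/b^5$ are deleted, and at most $M/b^3$ are present at its end. Each completed round of type $i$ creates at least $M/(6kb^3)$ of them. So the interval contains at most $7k$ completed rounds of type $i$.

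Let $q_i$ be the number of completed rounds of type at most $i$, with $q_0=0$. Then $q_i+1\le(7k+1)(q_{i-1}+1)$, so $q_t+1\le(8k)^k$. At most one round is started and not completed. Thus a $b$-th epoch is never reached, and the bounds hold for the whole execution. ∎

**Corollary 3.6.** *The main loop makes at most $3b^{38}$ recursive calls.*

*Proof.* An exhausted call receives at least $b^{t-40}$ external deletions. So there are at most $2N/b^t=2b^{38}$ such calls. By Lemmas 3.4 and 3.5, there are at most $b(2b^{21}+4b^{30})+1$ others. ∎

### 3.6 Completing the Proof of Theorem 3.1

**Thin outcomes.** Suppose a round of type $i$ gets stuck. By (I2) and Lemma 3.3, at most $M/b$ cells of $Y_i$ were members of type-$i$ connectors when the round began. The round used fewer than $M/(6k)$ further cells. So at least $M/(6k)$ cells remain colored, and
$$|Z|\ge b^{24}M/(6k)\ge2N/b^{12}.$$

A ball of radius $4^iw$ in $\Gamma\setminus F$ sees fewer than $b^3$ colors. Each color has at most $b^{i-1}b^{24}$ terminals. So the ball contains at most $b^{i+26}\le b^{t+26}=N/b^{12}$ vertices of $Z$, which gives (T2).

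There are fewer than $b$ rounds. Each creates at most $M/b^3$ connectors, and each connector has at most $b^3(4^kw+1)\le b^4$ vertices. Hence $\kappa(F)\le b^2M=N/b^{33}\le|Z|^2/(Nb^9)$, which gives (T1).

**The beacon.** We have $|U|\ge b^{24}b^t/2\ge N/b^{15}$, and $U$ is reset once per recursive call. This gives (B1).

Every cell of $A'$ has a walk in $H$ to the recursive root, of length at most $4^{t+1}+8^t4^{55}$. An edge of $H$ of length $4^i$ corresponds to two stored paths. Together they join the centers of its two stars, and have length at most $(4^i+1)w\le2\cdot4^iw$. These paths are intact, because both stars are still in $H$. So every $u\in U$ has a walk to the root of length at most
$$w+2w\,(4^{t+1}+8^t4^{55})\le8^{t+38}w=8^pw.$$
The walk in $H$ has $O(8^p)$ edges, and these bounds decrease geometrically along the recursion. This gives (B2).

**Running time.** Outside its recursive calls, the algorithm runs $b^{O(1)}$ ES-trees and star data structures, on $\Gamma$ or on $H$. Since $|H|=O(kM)$, this takes time $|\Gamma|b^{O(1)}$.

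Each recursive call has $N/b^{38}$ terminals, so by Corollary 3.6 the calls have at most $3N$ terminals in total. At recursion depth $j\le k$, the total is at most $3^jN\le bN$. The graph of each recursive call has size at most $b^4$ times its number of terminals. The total time is therefore $|\Gamma|b^{O(1)}$. ∎

## 4 Cores and Hub Graphs

This section solves both problems on normal graphs.

**Theorem 4.1.** *There is a deterministic algorithm that, given a normal graph undergoing edge deletions and a source $s$, has total update time $nb^{O(1)}$. For some $\beta=2^{O(k)}$, it answers the following queries in constant time.*

- **(a)** *Given $v$, return a value $a$ with $\mathrm{dist}(s,v)\le a\le(1+\epsilon)\,\mathrm{dist}(s,v)$.*
- **(b)** *Given $u$, $v$ and a power of two $D\ge1$, either correctly report that $\mathrm{dist}(u,v)>D$, or accept. If it accepts, then $\mathrm{dist}(u,v)\le a$, where $a=\beta D$.*

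*Whenever a query gives a finite upper bound $a$, a walk of length at most $a$ between the two vertices can be listed in time $O(1+a\log n)$.*

### 4.1 Hub Graphs

Let $r$ be a power of two, and let $\sigma\ge1$ satisfy $\sigma':=\sigma+4\eta\le2$. We consider a dynamic bipartite graph between $V$ and a set of *hubs*. Its edges are called *links*, and their weights are positive multiples of $\mu=\eta r/4$.

A *hop* consists of two links joining distinct vertices to a common hub. Its weight is the sum of the two link weights. A *route* is a sequence of consecutive hops.

The bipartite graph is an *$(r,\sigma)$-hub graph* if the following hold initially and after every deletion.

- **(H1)** A hop between $u$ and $v$ has weight at least $\mathrm{dist}(u,v)$, and hence at least 1.
- **(H2)** A hub is created together with all its links. Afterwards, links can only be deleted or made heavier. Each vertex takes part in at most $b^{31}$ *link events*, meaning creations, deletions and weight changes.
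- **(H3)** The ends of each edge $e$ of $G$ are joined by a hop of weight at most $\ell(e)+\eta r$.
- **(H4)** Each vertex $v$ has a *reach* $R\in[r,\lambda r]$, which may change over time. Every $u\ne v$ with $\mathrm{dist}(u,v)\le R$ has a hop to $v$ of weight at most $\sigma\,\mathrm{dist}(u,v)+\eta R$.

In Sections 4.1–4.4 we assume that such a hub graph is being maintained. Although its hubs change, a path of $G$ can be followed through one fixed set of vertices.

**Lemma 4.2.** *Let $P$ be a simple path in the current graph, starting at $x_0$. There is a set $W$ of at most $2+4\ell(P)/r$ **waypoints** on $P$, including both ends, and a function $\varphi$ on $W$ with*
$$\varphi(x_0)=0,\qquad \varphi\le\sigma'\ell(P)+\eta\lambda r,$$
*such that the following holds now and held at all earlier times. Every waypoint $x\ne x_0$ has a hop from some earlier waypoint $x'$, of weight at most $\varphi(x)-\varphi(x')$.*

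*Proof.* Let $\pi(x)$ be the length of $P$ from $x_0$ to $x$. For each interval $[ir/2,(i+1)r/2)$, put into $W$ the first and last vertices $x$ with $\pi(x)$ in that interval.

Call a waypoint $x$ a *jump* if its gap from the preceding waypoint is at least $r/2$. That gap is then a single edge $e_x$. Let $\psi(x)=\sigma'\pi(x)+\eta\lambda r$. Set $\varphi(x_0)=0$, set $\varphi(x)=\psi(x)-2\eta\ell(e_x)$ for jumps, and set $\varphi(x)=\psi(x)$ otherwise. Thus $\varphi\le\psi$.

If $x$ is a jump, (H3) gives a hop from the preceding waypoint $x'$. Its weight is at most $(1+2\eta)\ell(e_x)\le\varphi(x)-\psi(x')$, as required.

Otherwise, let $R$ be the reach of $x$ at the time in question. Let $x'$ be the first waypoint with $a:=\pi(x)-\pi(x')\le R$. It precedes $x$, and (H4) gives a hop of weight at most $\sigma a+\eta R$. There are three cases.

- If $x'=x_0$, this weight is at most $\psi(x)=\varphi(x)$.
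- If $a\ge R/2$, it is at most $\sigma'a=\varphi(x)-\psi(x')$.
- In the remaining case, $x'$ is a jump with $\ell(e_{x'})>R/2$, so $\varphi(x)-\varphi(x')\ge\sigma'a+\eta R$. ∎

### 4.2 Approximate Balls

**Lemma 4.3.** *Let $D\in[\lambda r,\lambda^2r]$, and let $S$ be a vertex set that only loses vertices. Let $X$ be a fixed set containing all vertices within distance $D$ of $S$. In total time $|X|b^{O(1)}$ we can maintain nondecreasing labels $\delta_S(v)\in[0,3D]\cup\{\infty\}$, for $v\in X$, such that:*

1. *if $\delta_S(v)<\infty$, a route from $v$ to $S$ of weight at most $\delta_S(v)$ can be listed in constant time per hop;*
2. *if $\mathrm{dist}(S,v)\le D$, then $\delta_S(v)\le\sigma'\,\mathrm{dist}(S,v)+\eta\lambda r$.*

*Each label changes at most $b$ times. Outside $X$ we set $\delta_S=\infty$.*

*Proof.* We label the vertices of $X$ and the hubs linked to them. Every label starts at 0, including those of hubs created later.

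A node $y$ is *supported* if $y\in S$, or if it has a link of some weight $\omega$ to a node $y'$ with $\delta_S(y')+\omega\le\delta_S(y)$. Initially and after each update, we repeatedly raise the finite label of an unsupported node by $\mu$. A label that exceeds $3D$ becomes $\infty$.

Each label is raised at most $3D/\mu+1\le b$ times. A link that does not support $y$ cannot do so until the label of $y$ rises. So each node scans each of its links once per label value, and (H2) gives the time bound. Following supporting links gives Property 1.

For Property 2, apply Lemma 4.2 to a current shortest path from $S$ to $v$. Note that $\varphi\le3D$. We show by induction along the waypoints that $\delta_S(x)\le\varphi(x)$. The first waypoint has always been in $S$, so its label is 0.

Consider a moment when the label of a later waypoint $x$ is raised. Let the hop given by Lemma 4.2 at that time go from $x'$ through a hub $y$ to $x$, with link weights $\omega_1,\omega_2$. By (H2), the first link has existed, with weight at most $\omega_1$, since $y$ was created. So the label of $y$ was never raised above $\varphi(x')+\omega_1$. Since $x$ is unsupported, its new label is at most $\delta_S(y)+\omega_2\le\varphi(x)$. ∎

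### 4.3 Maintaining a Core

A beacon is short-lived. We use a sequence of beacons to certify one long-lived set.

**Lemma 4.4.** *Let $d\in[\lambda r,\lambda^2r/2]$ be a power of two. Let $K\subseteq B(v,d)$ have size $N=b^j$, and let $X\supseteq B(v,3d)$ have size at most $bN$. In total time $|X|b^{O(1)}$ we can maintain a **core** $S\subseteq K$ until it **expires**, with the following guarantees.*

1. *The set $S$ only loses vertices, and $|S|\ge N/2$.*
2. *Any two vertices of $S$ are joined by a route of weight at most $2\alpha d$, which can be listed in time $O(1+\alpha d)$.*
3. *Say that the core **loses** a pair $(u,u')\in K^2$ if an edge deletion raises $\mathrm{dist}(u,u')$ above $2d$, and $u\in S$ just before that deletion. The core expires only after losing at least $N^2/b^{27}$ pairs.*

*Proof.* If $j=0$, keep $S=K$ forever. So assume $j\ge1$, which forces $d\ge1$. Start with $S=K$. Give the vertices of $X$ capacity 1, and give hubs infinite capacity.

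**The algorithm.** We work in phases. At the start of a phase, let $\Gamma$ be a copy of the current hub graph, restricted to the links at $X$, with weights divided by $\mu$. Run Theorem 3.1 on $\Gamma$, with any $N/b$ vertices of $S$ as terminals and with $w=5d/\mu\le10\lambda^2/\eta$.

After each deletion in $G$, delete from $\Gamma$ all vertices of $X$ that had a link event. Thus every link remaining in $\Gamma$ is a current link, with its current weight.

When the beacon algorithm stops, a new phase begins. If it stopped with a thin outcome $(F,Z,i)$, we first double the capacity of every vertex that lies in $F$ or was deleted during the phase.

We also run Lemma 4.3 from the beacon $U$, with $D=2d$, restarting it whenever $U$ is reset. We remove from $S$ every $u$ with $\delta_U(u)>5d$. The core expires when $|S|<N/2$, or at the $b^{29}$-th thin outcome.

**Routes.** Each $u\in S$ reaches the root with weight at most $5d+8^k\cdot5d=\alpha d$. Concatenate two such walks. The result consists of $O(8^k)$ simple paths, so only $O(8^k)$ of its hub visits return to the vertex they came from. Removing these visits leaves a route, whose hops each weigh at least 1. Since $d\ge1$, Property 2 follows.

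**Running time.** A thin outcome increases the total capacity of $X$ by at most $N$. So this total never exceeds $|X|+b^{29}N$, and each capacity doubles at most $b$ times.

An exhausted phase deletes capacity at least $N/b^{41}$. By (H2), each vertex is deleted in at most $b^{31}$ phases. So there are $b^{O(1)}$ phases, each taking time $|X|b^{O(1)}$.

**Expiry.** All pairs in $K$ start at distance at most $2d$. When a vertex $u$ is removed from $S$, Lemma 4.3 gives $\mathrm{dist}(u,U)>2d$. So the core has lost $(u,u')$ for each of the at least $N/b^{16}$ vertices $u'\in U$. If $|S|<N/2$, it has thus lost at least $N^2/(2b^{16})$ pairs.

It remains to show that, if fewer than $N^2/b^{27}$ pairs are ever lost, there are fewer than $b^{29}$ thin outcomes. For each pair in $K^2$, take the last phase at whose start its distance is at most $2d$. Fix a shortest path at that time, and its waypoints from Lemma 4.2. There are at most $b$ waypoints, and they lie in $X$. At the start of that phase and of every earlier one, $\Gamma$ joins the pair by a path of length at most $w$ that uses only hubs and these waypoints.

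A thin outcome has $|Z|\ge N/b^{13}$. By (T2), at least $N^2/(2b^{26})$ pairs in $Z^2$ are at distance more than $w$ in $\Gamma\setminus F$. More than $N^2/b^{27}$ of these pairs are never lost. Since $Z\subseteq S$ at the start of the phase, each such pair was then at distance at most $2d$ in $G$.

The set $F$ contains no hub, because its capacity is finite. So each such pair has a waypoint that lies in $F$ or was deleted, and the capacity of that waypoint doubles. This can happen at most $b^2$ times per pair. As there are $N^2$ pairs, there are fewer than $b^{29}$ thin outcomes. ∎

### 4.4 Covering the Graph by Cores

Let $\tau\in[64,\theta]$ be a power of two, and set $d_j=\tau^j\lambda r$. For $0\le j<k$, a *level-$j$ core* is a core $S$ with $N=b^j$ and $d=d_j$. It comes with the labels $\delta_S$ of Lemma 4.3, for $D=d_{j+1}/4$. It *covers* $v$ if $\delta_S(v)\le5d_j$.

**Lemma 4.5.** *In total time $nb^{O(1)}$ we can maintain a collection of cores such that every vertex is always covered by an unexpired core. Over the whole execution, each vertex has a finite label in at most $2kb^{29}$ cores.*

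*Proof.* After each deletion, update the existing cores and drop the expired ones. Then, and also at initialization, repeat the following while some vertex $v$ is uncovered.

Find the least $j\ge0$ with $|B(v,d_{j+1})|\le b^{j+1}$. Then $j<k$ and $|B(v,d_j)|\ge b^j$. Create a level-$j$ core, whose set $K$ consists of $b^j$ vertices of $B(v,d_j)$. Its *region* is $X=B(v,d_{j+1}/3)$, which meets the requirements of Lemmas 4.3 and 4.4.

The new core has lost no pairs, so it does not expire at once, and it covers $v$. Since degrees are bounded, truncated runs of Dijkstra's algorithm find $j$, $K$ and $X$ in time $|X|b^{O(1)}$.

Unexpired cores of the same level are disjoint. Indeed, if the new set $K$ met a level-$j$ core $S$, then $\delta_S(v)\le3d_j$, and $v$ would already be covered. The distance of a pair crosses $2d_j$ only once. Hence each pair is lost by at most one level-$j$ core.

Now fix a vertex $u$, and consider all level-$j$ cores whose regions contain $u$. Let $v$ be the vertex for which the first of them was created, and let $Q=B(v,d_{j+1})$ at that time. Distances never decrease, so the set $K$ of each of these cores lies in $Q$. Also $|Q|\le b^{j+1}$.

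By Lemma 4.4, at most $|Q|^2/b^{2j-27}\le b^{29}$ of these cores expire. By disjointness, at most $2b$ are unexpired at any time. So each vertex lies in at most $2kb^{29}$ regions. Summing the cost $|X|b^{O(1)}$ over all regions gives the time bound, including the cost of forwarding link events. ∎

### 4.5 Completing the Proof of Theorem 4.1

**Lemma 4.6.** *Given an $(r,\sigma)$-hub graph, we can maintain an $(r^+,\sigma+4\eta)$-hub graph, where $r^+=\theta\lambda r/8$, in total time $nb^{O(1)}$, provided that $\sigma+8\eta\le2$. A new hop of weight $a$ can be expanded in time $O(a)$ into an edge of $G$ or a route of the old hub graph, of weight at most $a$.*

*Proof.* Apply Lemma 4.5 with $\tau=\theta$. Create two kinds of hubs.

- Each edge $e$ of $G$ has a hub, linked to both its ends with weight $\ell(e)/2$.
- Each unexpired level-$j$ core $S$ has a hub. It is linked to every $u$ with $\delta_S(u)<\infty$, with weight $\delta_S(u)+\alpha d_j$.

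Round all weights up to multiples of $\eta r^+/4$.

Lemmas 4.3 and 4.4 give the expansion of hops, and hence (H1). Labels never decrease, and each vertex has at most $2kb^{29}(b+2)+6\le b^{31}$ link events. This gives (H2), and (H3) is immediate.

For (H4), let $S$ be a level-$j$ core covering $v$, and set $R=d_{j+1}/8\in[r^+,\lambda r^+]$. If $\mathrm{dist}(u,v)\le R$, then $\mathrm{dist}(S,u)\le\mathrm{dist}(u,v)+5d_j\le d_{j+1}/4$. So $\delta_S(u)\le\sigma'\,\mathrm{dist}(u,v)+11d_j$. Since $\theta\ge64\alpha/\eta$, the hop through the hub of $S$ weighs at most
$$\sigma'\,\mathrm{dist}(u,v)+(2\alpha+16)d_j+\eta r^+/2\le\sigma'\,\mathrm{dist}(u,v)+\eta R. \qquad ∎$$

Let $D_{\max}=n^{O(1)}$ be a power of two that exceeds the total length of $G$. We maintain a hub graph for each power of two $r\in[1/(\theta\lambda),D_{\max}]$, and update them in increasing order of $r$.

For $r<1$, the edge hubs alone form an $(r,1)$-hub graph, because (H4) is vacuous with $R=r$. For $r\ge1$ we use Lemma 4.6. There are $O(\log n)$ scales, so our choice of $\eta$ ensures $\sigma+8\eta\le1+\epsilon/2$ throughout. A route of weight $a$ expands into a walk of $G$ in time $O(a)$ per scale.

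For each power of two $D\in[1,D_{\max}]$, we build two more structures on the hub graph with $r=D/\lambda$.

**Query (a).** Run Lemma 4.3 with $S=\{s\}$ and $X=V$. For each $v$, store its least label over all $D$. The scale with $\mathrm{dist}(s,v)\le D<2\,\mathrm{dist}(s,v)$ gives a label of at most $(1+\epsilon/2+2\eta)\,\mathrm{dist}(s,v)\le(1+\epsilon)\,\mathrm{dist}(s,v)$.

**Query (b).** Run Lemma 4.5 with $\tau=64$, so that $d_0=D$. Each vertex keeps a list of the cores covering it, and each core keeps a dictionary on its region. Queries with $D>D_{\max}$ use $D_{\max}$.

Given $u$ and $v$, take a core $S$ covering $v$, say of level $j$. Accept if and only if $\delta_S(u)<\infty$. If $\mathrm{dist}(u,v)\le D$, then $\mathrm{dist}(S,u)\le6d_j\le d_{j+1}/4$, so we accept. If we accept, there is a route from $u$ to $v$ of weight at most
$$48d_j+2\alpha d_j+5d_j\le\beta D,\qquad\text{where }\beta=(2\alpha+53)64^{k-1}=2^{O(k)}.$$

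This proves Theorem 4.1. ∎

## 5 SSSP

We now prove Theorem 1.1. Here $G$ is again the input graph, with $n$ vertices and $m$ edges.

**Data Structures and Update Time.** Let $\xi=\epsilon/(C'\log n)$, for a large constant $C'$. For each power of two $z\in[n^{-3},n^3L]$, run Theorem 4.1 on $G_z$ with accuracy $\xi$. The total update time is
$$m\cdot n^{O(1/k)}\,(2^k\epsilon^{-1}\log n)^{O(k)}\log(2L).\tag{1}$$
Taking $k=\big\lceil\min\{\log^{1/3}n,\sqrt{\log n/\log(2/\epsilon)}\}\big\rceil$ gives the stated bound.

Fix a query vertex $v\ne s$, and let $d=\mathrm{dist}(s,v)$. Let $a_z$ be the estimate from $G_z$, multiplied by $z/h$. By Observation 2.1, $a_z\ge d$, and a simple path of length at most $a_z$ can be listed in time $O((a_z/z)\log^2n)$. Moreover, every $s$-$v$ path $P$ with $\ell(P)\le zn^5$ satisfies
$$a_z\le(1+\xi)(\ell(P)+2z|P|).\tag{2}$$

**Responding to dist-query.** Say that $z$ *passes* if $a_z\le6nz$. By (2), it passes whenever $d\le nz$. The smallest $z$ fails, because $d\ge1$. If the largest $z$ fails, then $d=\infty$.

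Otherwise, binary search finds a passing $z$ such that $z/2$ fails. With $\Lambda=nz$, we have $\Lambda/2<d\le6\Lambda$. Let $z_0$ be the largest power of two that is at most $\xi\Lambda/(4n)$. We return $a_{z_0}$, which is at most $(1+\xi)^2d$ by (2).

**Responding to path-query.** Let $z_i=2^iz_0$ for $0\le i\le I$, where $I=O(\log n)$ is the first index with $z_I\ge\Lambda$. Choose the $i$ that minimizes $(1+\xi)^{-3i}a_{z_i}$, and return the simple path $P$ obtained from $G_{z_i}$. Then
$$\ell(P)\le a_{z_i}\le(1+\xi)^{3I+2}d\le(1+\epsilon)d.$$

We claim that $d/z_i=O(|P|/\xi)$, which gives the query time. This is clear if $i=I$. Suppose $i<I$ and $2z_{i+1}|P|\le\xi d$. Then (2) gives
$$a_{z_{i+1}}\le(1+\xi)^2\ell(P)\le(1+\xi)^2a_{z_i},$$
contradicting the choice of $i$. ∎

## 6 APSP

We now prove Theorem 1.2.

**Data Structures and Update Time.** Run Theorem 4.1 on the same graphs $G_z$, with $\epsilon=1/2$ and with $k$ replaced by a large enough constant multiple of $k$. For $k\le c\log^{1/3}n$ with $c$ small, bound (1) is $O(mn^{1/k}\log(2L))$, and still $\beta=2^{O(k)}$.

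Fix query vertices $u\ne v$, and let $d=\mathrm{dist}(u,v)$. For powers of two $\Lambda\ge1$ and $1\le q<2n$, let $\mathrm{Test}(\Lambda,q)$ be query (b) in $G_{\Lambda/q}$ with $D=4hq$. Observation 2.1 gives two facts.

- If some $u$-$v$ path has length at most $\Lambda$ and at most $q$ edges, the test accepts.
- If the test accepts, a simple $u$-$v$ path of length at most $4\beta\Lambda$ can be listed in time $O(\beta q\log^2n)$.

**Responding to dist-query.** Fix $q\in[n,2n)$, and let $\Lambda$ range over the powers of two in $[1,2nL]$. If the largest is rejected, then $d=\infty$. Otherwise, binary search finds an accepted $\Lambda$ such that $\Lambda=1$ or $\Lambda/2$ is rejected. Then $\Lambda/2\le d\le4\beta\Lambda$. We return $4\beta\Lambda$, which is at most $8\beta d$.

**Responding to path-query.** Let $\Lambda'$ be the power of two in $[4\beta\Lambda,8\beta\Lambda)$. Run $\mathrm{Test}(\Lambda',q)$ for $q=1,2,4,\dots$ until it accepts. Since $d\le\Lambda'$, this happens for some $q<2|P^*|$. The resulting path has length at most $4\beta\Lambda'\le64\beta^2d$, and it is listed in time $O(\beta|P^*|\log^2n)$. ∎

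## Appendix A. An Obstacle to Subexponential Stretch

Any deterministic decremental APSP algorithm that reports paths with stretch $\gamma$ gives a *short cycle decomposition* of an unweighted graph, as follows.

While an edge $uv$ remains, delete it and query the pair $(u,v)$. If the estimate is at most $2k\gamma$, request a path, output the cycle that it forms with $uv$, and delete the path. Otherwise, set $uv$ aside.

The cycles are edge-disjoint and have length $O(k\gamma^2)$. The edges set aside contain no cycle of length at most $2k+1$, because the first edge of such a cycle to be processed would have passed the test. By the Moore bound, there are $O(n^{1+1/k})$ such edges.

So stretch $2^{o(k)}$ in Theorem 1.2 would give such a decomposition, with cycles of length $2^{o(k)}$, in time $mn^{O(1/k)}$. In the published algorithms with this running time that we know of [LSY19, PY19], the cycle length is exponential in $k$. This is not a lower bound, and it does not apply to algorithms that report only distances.
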